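\documentclass[10pt]{amsart}
\usepackage{amssymb}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\w}{\wedge}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[The Gauss map of Weingarten surfaces]
      {Omitted Values of the Gauss Map\\
       for a class of\\
       Weingarten Surfaces}
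\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bryant's device of studying a Weingarten surface in a conformal
structure other than the induced one is applied to the value
distribution of the Gauss map. We prove that a complete surface
in~$\bbE^3$ that satisfies a uniformly elliptic Weingarten relation
of minimal type is a plane if its Gauss map omits five points. For
every such relation, any four points are omitted by some complete
non-planar solution.

This extends the theorems of Osserman, Xavier and Fujimoto, with the
sharp number, to a class of surfaces that has no Weierstrass
representation. The earlier results for this class required the Gauss
map to omit a hemisphere.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\setcounter{theorem}{-1}

\section{Introduction}\label{sec: intro}

The normals of a complete minimal surface in~$\bbE^3$, other than a
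plane, point in nearly every direction. Osserman~\cite{Os}, answering
a question of Nirenberg, showed that they are dense in the sphere.
Xavier~\cite{Xa} showed that they omit at most six directions, and
Fujimoto~\cite{Fu} lowered this number to four, which is attained by
Scherk's surface. All three proofs depend on the Weierstrass
representation.

Our purpose is to show that Fujimoto's Theorem is really a consequence
of ellipticity. Let $H$ and~$K$ be the mean and Gaussian curvatures of
a complete surface, and suppose that $H=f(H^2{-}K)$, where $f(0)=0$
and $4t\,f'(t)^2\le L^2$ for some constant~$L<1$. Such a relation is
said to be \emph{uniformly elliptic of minimal type}. We prove that
\emph{either the surface is a plane or its Gauss map omits at most four
points}, and that, for each relation, any four points can be omitted.
The relation need only be Lipschitz in the principal curvatures, so
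surfaces whose principal curvatures have a constant negative ratio are
included. For surfaces of bounded curvature, the ellipticity need not
be uniform.

The Gauss map of such a surface is quasiconformal. Simon~\cite{Si}
proved Bernstein's Theorem for graphs with quasiconformal Gauss map
and raised the corresponding question for Osserman's Theorem.
Fern\'andez, G\'alvez and Mira~\cite{FGM}, who point to this
long-standing problem, proved that a surface in our class is a plane
if its Gauss map omits an open \emph{hemisphere}. Barbieri, G\'alvez,
Lian and Zhang~\cite{BGLZ} extended their results to Lipschitz
relations. As far as we know, even the density of the normals had not
been established for this class, except under a hypothesis such as
finite total curvature (for which, see~\cite{EM}). In a different
direction, Jenkins~\cite{Je} extended Osserman's Theorem to the
extremals of parametric integrands, whose support functions satisfy a
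linear equation.

The starting point of the proof is an idea of Bryant~\cite{Br}. He
showed that, on a surface with $H=f(H^2{-}K)$, the Codazzi equations
make a certain quadratic differential holomorphic, provided that one
uses a conformal structure built from the solution itself. We apply
this idea to the \emph{difference} of two solutions, taken at points
with the same normal. In a suitable conformal structure the difference
is holomorphic up to a continuous nonvanishing factor, so its zeros can
be counted and cannot be removed by perturbation. This is done
in~\S\ref{sec: frame}. In~\S\ref{sec: four} we use it to construct a
two-parameter family of solutions of Scherk type.
In~\S\ref{sec: five} we show that a surface omitting five points leads
to a smallest member of this family with which contact is possible,
and that there can be no such member. The main difficulty is that the
contact might escape into an end. A second change of conformal
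structure is used to prevent this. In~\S\ref{sec: boundary} we deduce
a curvature estimate.

Several other ideas are borrowed. Differences of solutions with
parallel normals go back to Alexandrov. Comparison with Scherk's
surface was used by Finn and Osserman~\cite{FO}, and comparison with a
whole family of solutions by G\'alvez and Mira~\cite{GM}. Rescaling
and compactness were applied to the Gauss map of minimal surfaces by
Ros~\cite{Ro}. Our use of the persistence of contact is modeled on the
positivity of intersections in Gromov's theory~\cite{Gr}.

\section{The moving frame and a change of conformal structure}
\label{sec: frame}

All surfaces will be connected, oriented and immersed of class~$C^2$.
We use the complex notation of~\cite{Br}, writing~$\psi$ for the form
that is there called~$\pi$. Let $N$ denote the position vector of the
unit sphere~$S^2$, let $(\eb_1,\eb_2,\eb_3)$ be a local oriented
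orthonormal frame field with $\eb_3=N$, and let
$\omega_{ij}=\eb_i\cdot\d\eb_j$. If
\[
\eb=\tfrac12(\eb_1-\iC\,\eb_2),\qquad
\psi=\omega_{31}-\iC\,\omega_{32},\qquad \rho=\omega_{21},
\]
then the structure equations are
\be\label{eq: structure}
\d\eb=\iC\rho\,\eb+\tfrac12\psi\,N,\qquad
\d N=-\eb\,\bar\psi-\bar\eb\,\psi,\qquad
\d\psi=\iC\rho\w\psi .
\ee
We give~$S^2$ the complex structure in which~$\psi$ has type~$(1,0)$.
For a unit vector~$v$, we orient the plane~$v^\perp$ by its normal~$v$,
identify it with~$\bbC$, and let~$\Pi_v$ be the orthogonal projection
onto it. With these conventions the complex line bundle~$N^\perp$
over~$S^2$ has degree~$-2$.

For an immersion $\xb:M\to\bbE^3$, we pull all of this back by the
Gauss map, which is also denoted by~$N$. Then
\[
\d\xb=\eb\,\omega+\bar\eb\,\bar\omega,\qquad
\psi=z\,\omega+H\,\bar\omega,\qquad |z|^2=H^2-K,
\]
and the principal curvatures are $H\pm|z|$. We write $|A|=|H|+|z|$ for
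the norm of the shape operator. The relations to be studied are
\be\label{eq: W}
H=h(|z|),\qquad h(0)=0,\qquad |h(r)-h(r')|\le L\,|r-r'|,
\ee
where $h:[0,\infty)\to\bbR$ and $L<1$. (In the notation of the
introduction, $h(r)=f(r^2)$.) Since $|H|\le L|z|$, the umbilics are
the zeros of~$\d N$.

Away from the umbilics, we can use~$N$ as a parameter and solve
for~$\omega$:
\[
\omega=\varphi\,\psi+\tau\,\bar\psi,\qquad
|\varphi|\pm\tau=\bigl(|z|\pm H\bigr)^{-1}.
\]
Set $\Lambda=(1+L)/(1-L)$. The two increasing functions $r\pm h(r)$
have ratio between $\Lambda^{-1}$ and~$\Lambda$, and so do their
increments. Hence the increments of their reciprocals have ratio
between $\Lambda^{-3}$ and~$\Lambda^3$. It follows that \eqref{eq: W}
is equivalent to
\be\label{eq: dual}
\tau=\tilde h(|\varphi|),
\ee
where $\tilde h:[0,\infty)\to\bbR$ vanishes at~$0$ and has Lipschitz
constant at most $\ell=(\Lambda^3-1)/(\Lambda^3+1)<1$.

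Suppose that $U$ is an oriented Riemannian surface with a $C^1$ map
$N:U\to S^2$. By a \emph{tangent form} on~$U$ we mean a closed,
locally square integrable, $\bbE^3$-valued $1$-form~$\theta$ with
$N\cdot\theta=0$. Writing $\theta=\eb\,\sigma+\bar\eb\,\bar\sigma$, we
see from~\eqref{eq: structure} that closure amounts to
\be\label{eq: codazzi}
\d\sigma=-\iC\rho\w\sigma,\qquad \re(\psi\w\sigma)=0.
\ee
When $U$ is an open subset of~$S^2$, or a covering space of one, we
put $\sigma=\varphi\,\psi+\tau\,\bar\psi$. Then \eqref{eq: codazzi}
says that~$\tau$ is real and that the Codazzi equation
\be\label{eq: codazzi2}
(\d\varphi+2\iC\varphi\rho)\w\psi+\d\tau\w\bar\psi=0
\ee
holds. If \eqref{eq: dual} holds as well, we call~$\theta$ a
\emph{solution}.

We shall need some facts about quasiregular mappings, i.e., continuous
maps of class $W^{1,2}_{\rm loc}$ with $|f_{\bar u}|\le k|f_u|$
for some $k<1$. They can be found in~\cite[Chapters 3--5]{AIM}. Every
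measurable Beltrami coefficient of norm at most~$k$ belongs to a
quasiconformal homeomorphism, and every quasiregular map is a
holomorphic function of such a homeomorphism. Quasiconformal
homeomorphisms preserve $W^{1,2}_{\rm loc}$ and lie
in~$W^{1,p}_{\rm loc}$ for some~$p>2$. They are locally quasisymmetric,
locally H\"older with exponent $(1-k)/(1+k)$, and form compact families
when normalized.

Consequently, \emph{Hurwitz's Theorem} holds in the following form.
Let $f_j\to f$ locally uniformly, where the~$f_j$ are quasiregular with
a common~$k$ and $f$ is not constant. Then $f$ is quasiregular and
omits any value omitted by all the~$f_j$. If $f$ is injective near a
point~$p$, then the~$f_j$ are eventually injective on a fixed
neighborhood of~$p$. If it is not, then the~$f_j$ have branch points
converging to~$p$.

We also need the following result~\cite[Theorems 1.1 and 1.2]{ACFJK},
which we have combined with the Caccioppoli inequality.

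\begin{theorem}[Astala, Clop, Faraco, J\"a\"askel\"ainen, Koski]
\label{thm: schauder}
Let $f\in W^{1,2}_{\rm loc}$ satisfy $f_{\bar u}=\cB(u,f_u)$ on the
unit disk, where $\cB(u,0)=0$ and
\[
|\cB(u,q)-\cB(u',q')|\le k\,|q-q'|+C_0\,|u-u'|\,(|q|+|q'|),\qquad k<1.
\]
Then $f$ is $C^1$, and $\|\d f\|_{C^\beta}\le C\osc f$ on the disk of
radius~$\frac12$, where $\beta>0$ and~$C$ depend only on~$k$
and~$C_0$. If $f$ is injective, then its Jacobian is everywhere
positive.
\end{theorem}

To see how this applies, call a set of real-linear maps
$\bbC\to\bbC$ \emph{elliptic} if it consists of the maps
$u\mapsto qu+\cB(q)\bar u$, $q\in\bbC$, where $\cB(0)=0$ and $\cB$ has
Lipschitz constant $k<1$. If we compose an elliptic set on both sides
with orientation preserving linear isomorphisms, the result is again
elliptic, with a constant that depends only on~$k$ and on their
distortions. Indeed, the differences of its elements preserve
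orientation and have bounded distortion. Hence the map taking an
element to its complex-linear part is bi-Lipschitz, and it is onto by
invariance of domain.

Now \eqref{eq: W} and \eqref{eq: dual} both define elliptic sets. Thus,
on regions where $N\cdot v\ge\frac12$, Theorem~\ref{thm: schauder}
applies to two kinds of maps:
\begin{enumerate}
\item[(i)] a primitive of $\Pi_v\theta$, where $\theta$ is a solution;
\item[(ii)] the conjugate of $\Pi_vN$, as a function of $\Pi_v\xb$, on
a surface that satisfies \eqref{eq: W} and has $|A|\le1$.
\end{enumerate}
The constants remain valid when a small disk is dilated to unit size.
In particular, solutions are continuous, and they converge locally
uniformly whenever these primitives do.

Let us call a tangent form \emph{regular} if
$|\sigma^{0,1}|\le k|\sigma^{1,0}|$ for some constant $k<1$. The local
primitives of~$\Pi_v\theta$ are then quasiregular where
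$N\cdot v\ge\frac12$. By~\eqref{eq: dual}, the difference of two
solutions satisfies $|\tau|\le\ell|\varphi|$, so it is regular.
Everything that follows rests on the next proposition.

\begin{proposition}\label{prop: hol}
Let $\theta$ be a regular tangent form on a connected surface~$U$.
There is a complex structure on~$U$, quasiconformally equivalent to the
given one, in whose local coordinates
\be\label{eq: hol}
\sigma=\E^{s}F(\zeta)\,\d\zeta,
\ee
with $s$ continuous and $F$ holomorphic. Either $\theta\equiv0$ or the
zeros of~$F$ are isolated. If $N(p)\cdot v>0$, then $F(p)=0$ if and
only if the primitive of~$\Pi_v\theta$ is injective on no neighborhood
of~$p$.
\end{proposition}

\begin{proof}
The Beltrami coefficient $\sigma^{0,1}/\sigma^{1,0}$, taken to be zero
where $\sigma=0$, does not depend on the frame. It defines a complex
structure in which $\sigma=g\,\d\zeta$ with $g\in L^2_{\rm loc}$. The
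first equation of~\eqref{eq: codazzi} persists in the new coordinate,
since the primitives of~$\theta$ remain in~$W^{1,2}_{\rm loc}$. It
reads $g_{\bar\zeta}=-\iC\rho_{\bar\zeta}\,g$, where
$\rho_{\bar\zeta}$ is the coefficient of $\d\bar\zeta$ in~$\rho$.

The form~$\rho$ is locally bounded in the old coordinate, so
$\rho_{\bar\zeta}\in L^p_{\rm loc}$ for some $p>2$. The Cauchy
transform therefore gives a continuous $s\in W^{1,p}_{\rm loc}$ with
$s_{\bar\zeta}=-\iC\rho_{\bar\zeta}$. By Weyl's Lemma, $F=\E^{-s}g$ is
holomorphic.

Finally, suppose that $F$ vanishes to order $j\ge0$ at $\zeta(p)=0$.
Then the primitive of~$\Pi_v\theta$ is $C^1$ in~$\zeta$ and equals
$T(\zeta^{j+1})+o(|\zeta|^{j+1})$, where $T$ is a real-linear
isomorphism. It is locally injective exactly when $j=0$.
\end{proof}

We call the zeros of~$F$ the \emph{branch points} of~$\theta$. If
$\theta\equiv0$, every point counts as a branch point.

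\section{Surfaces that omit four points}\label{sec: four}

Fix a relation~\eqref{eq: W} and four distinct points $a_1,\dots,a_4$
of~$S^2$, to be called the \emph{poles}. Let $\Omega$ be their
complement and let $\delta(y)$ be the distance from~$y$ to the nearest
pole. In this section, constants depend only on~$L$ and the poles, and
$X\asymp Y$ means that $X/Y$ lies between two positive constants.

Let $\cH$ be the real Hilbert space of tangent forms on~$\Omega$ with
\[
\|\theta\|^2=\int_\Omega|\theta|^2\,\delta^{2\eta}\,\d A<\infty.
\]
Here $0<\eta\le(1-\ell)/(1+\ell)$, and $\eta$ will be decreased once
below. We use the same weighted norm for functions. The period
of~$\Pi_{a_j}\theta$ around~$a_j$ will be denoted by
$\per_j\theta\in\bbC$. It is a continuous linear function of~$\theta$.
Let $\cC\subset\cH$ be the cone defined by $|\tau|\le\ell|\varphi|$.

\begin{proposition}\label{prop: count}
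A nonzero $\theta\in\cC$ has no branch points, and none of the four
periods $\per_j\theta$ vanishes. If $2\pi\iC\gamma=\per_j\theta$, then
near~$a_j$
\be\label{eq: E}
\Pi_{a_j}\theta=\gamma\,\d\log E,
\ee
where $E$ is quasiregular, vanishes at~$a_j$, and has local degree one
there.
\end{proposition}

\begin{proof}
The complex structure of Proposition~\ref{prop: hol} extends across
the poles, and so does the function~$s$. If $\zeta$ is centered at a
pole, then H\"older continuity shows that $|\zeta|/\delta^\eta$ is
bounded. Thus $\zeta F$ is square integrable, and $F$ has at worst a
simple pole.

Now $\theta$ is a section of the tensor product of~$N^\perp$ with the
canonical bundle of the new structure, and this product has
degree~$-4$. By~\eqref{eq: hol}, the number of poles of~$F$ exceeds
the number of its zeros by four. Hence there are four simple poles and
no zeros.

Near~$a_j$ we therefore have
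$\Pi_{a_j}\theta=\gamma\,\d\zeta/\zeta+o\bigl(|\d\zeta/\zeta|\bigr)$
with $\gamma\ne0$, and $2\pi\iC\gamma$ is the period. The function~$E$
defined by~\eqref{eq: E} is single valued, has winding number one, and
satisfies $\log|E|=(1+o(1))\log|\zeta|$. Its singularity at~$a_j$ is
thus removable.
\end{proof}

\begin{proposition}\label{prop: exist}
For every $c\in\bbC$ there is a unique solution $\theta_c\in\cH$ with
$\per_1\theta_c=c$. Moreover, $\cC$ is weakly sequentially closed, and
$\|\theta\|\le C|\per_1\theta|$ on~$\cC$.
\end{proposition}

\begin{proof}
We first show that, for $\theta\in\cH$ and a function $\epsilon\ge0$,
\be\label{eq: apriori}
|\tau|\le\ell|\varphi|+\epsilon\quad\Longrightarrow\quad
\|\theta\|\le C\bigl(\|\epsilon\|+|\per_1\theta|\bigr).
\ee
For each $B>(1+\ell^2)/(1-\ell^2)$, the hypothesis implies
\be\label{eq: pointwise}
|\varphi|^2+\tau^2\le B\,(|\varphi|^2-\tau^2)+C_B\,\epsilon^2 .
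\ee
If $V=V_1+\iC V_2$ is a local primitive of~$\Pi_v\theta$, then
$\d V_1\w\d V_2=(N\cdot v)(|\varphi|^2-\tau^2)\,\d A$. Thus, where
$N\cdot v\ge\frac12$,
\be\label{eq: jac}
|\theta|^2\,\d A\le C\,\d V_1\w\d V_2+C'\epsilon^2\,\d A .
\ee

Suppose that \eqref{eq: apriori} fails. Then there are $\theta^i$
of norm one with $\|\epsilon^i\|\to0$ and $\per_1\theta^i\to0$, and we
may assume that they converge weakly. Jacobians are weakly continuous
as distributions, and the left side of~\eqref{eq: pointwise} is weakly
lower semicontinuous. Hence the limit lies in~$\cC$. (This also shows
that $\cC$ is weakly sequentially closed.) By
Proposition~\ref{prop: count}, the limit is zero. So all four periods
of~$\theta^i$ tend to zero, and, by Rellich's Theorem, suitable local
primitives tend to zero in~$L^2$. Multiplying~\eqref{eq: jac} by the
square of a cutoff function and integrating by parts, we find that
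$\theta^i\to0$ in~$L^2_{\rm loc}(\Omega)$.

Near~$a_j$, take $v=a_j$ and use conformal cylindrical coordinates
$(t,\vartheta)$, $t>0$, with $\delta\asymp\E^{-t}$. Write
$V=V^\circ+\vartheta P/2\pi$, where $|P|=|\per_j\theta|$ and $V^\circ$
is single valued. The Jacobians of~$V$ and~$V^\circ$ differ by at most
$|P|\,|\d V^\circ|$. Let $\chi(t)\ge0$ vanish near $t=0$ and equal
$\E^{-2\eta t}$ for $t\ge1$. By Stokes' Theorem and Wirtinger's
inequality,
\[
\Bigl|\int\chi\,\d V_1^\circ\w\d V_2^\circ\Bigr|
=\Bigl|\int\chi'(t)\Bigl(\oint V_1^\circ\,\d V_2^\circ\Bigr)\d t\Bigr|
\le\int|\chi'|\,|\d V^\circ|^2\,\d t\,\d\vartheta .
\]
There is no contribution from infinity, because $\|\theta\|<\infty$.
For $t\ge1$ we have $|\chi'|=2\eta\chi$. If $\eta$ is small enough,
depending only on~$\ell$, then \eqref{eq: jac} yields
\[
\int_{t>1}|\theta|^2\,\delta^{2\eta}\,\d A
\le C\Bigl(\|\epsilon\|^2+|P|^2+\int_{0<t<1}|\theta|^2\,\d A\Bigr).
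\]
It follows that $\|\theta^i\|\to0$, a contradiction. This
proves~\eqref{eq: apriori}.

Now, for $0\le\lambda\le1$, define a map from~$\cH$ to the product of
the weighted $L^2$ space with~$\bbC$ by
\[
\Phi_\lambda(\theta)=
\bigl(\tau-\lambda\,\tilde h(|\varphi|),\ \per_1\theta\bigr).
\]
Applying~\eqref{eq: apriori} to a difference gives
$\|\theta-\theta'\|\le C\|\Phi_\lambda(\theta)-\Phi_\lambda(\theta')\|$.
It remains to show that $\Phi_1$ is onto.

The linear map~$\Phi_0$ has closed range. For given~$\tau$,
\eqref{eq: codazzi2} is an inhomogeneous Cauchy--Riemann equation for
the quadratic differential~$\varphi\,\psi^2$. The bundle of quadratic
differentials with at most simple poles at the~$a_j$ has degree zero,
so it is trivial. The equation can therefore be solved in~$\cH$ for
every smooth~$\tau$ with compact support in~$\Omega$. For $\tau=0$ its
solutions form a real plane, on which $\per_1$ is injective and hence
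onto. Thus $\Phi_0$ is onto. Since $\Phi_\lambda-\Phi_{\lambda'}$ has
Lipschitz constant at most $C|\lambda-\lambda'|$, the contraction
principle carries surjectivity from $\lambda=0$ to $\lambda=1$ in
finitely many steps.
\end{proof}

Note that $\theta_0=0$ and that $\theta_c-\theta_{c'}\in\cC$. We shall
need uniform information about these differences.

\begin{proposition}\label{prop: uniform}
Let $\cC_1$ be the set of $\theta\in\cC$ with $|\per_1\theta|=1$.
\begin{enumerate}
\item[(a)] Every sequence in~$\cC_1$ has a subsequence whose local
primitives, suitably normalized, converge locally uniformly to those of
an element of~$\cC_1$.
\item[(b)] For $\theta\in\cC_1$ we have $|\gamma|\asymp1$
in~\eqref{eq: E}. The functions~$E$ may be taken from a compact family
of uniformly quasiconformal embeddings of a fixed closed disk about the
pole, with $|E|\ge2$ on its boundary.
\item[(c)] There is a constant $\epsilon_0>0$ with the following
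property. Let $\Delta_y$ be the disk of radius $\epsilon_0\delta(y)$
about $y\in\Omega$. Let $v$ be the nearest pole if $y$ lies in one of
the disks in~{\rm(b)}, and let $v=y$ otherwise. Then, for
$\theta\in\cC_1$, the primitive of~$\Pi_v\theta$ is injective
on~$\Delta_y$, and its oscillation is $\asymp1$ both on~$\Delta_y$ and
on the concentric disk of half the radius. If $|E(y)|\le1$, then
$|E/E(y)-1|\le\frac12$ on~$\Delta_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop: exist}, $\cC_1$ is weakly sequentially
compact. Uniformly quasiregular maps of bounded energy are locally
equicontinuous, so (a) follows. The periods are weakly continuous and
never zero, so $|\gamma|\asymp1$.

Normalize~$E$ to be~$1$ at a fixed point near the pole. Along a
sequence as in~(a), the functions~$E$ converge on a punctured disk,
and so on the whole disk by the maximum principle. The limit has local
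degree one at the pole. By Hurwitz's Theorem and compactness, all the
functions~$E$ are injective on one disk about the pole. Shrinking this
disk and multiplying~$E$ by a constant gives~(b).

Near the poles, (c) follows from~\eqref{eq: E} and the quasisymmetry
of~$E$. On a compact subset of~$\Omega$, it follows from~(a), the
absence of branch points, and Hurwitz's Theorem.
\end{proof}

\begin{theorem}\label{thm: four}
Given a relation~\eqref{eq: W} and four distinct points of~$S^2$,
there is a complete surface that satisfies the relation and whose Gauss
map omits exactly those points.
\end{theorem}

\begin{proof}
We claim that, for $c\ne0$,
\be\label{eq: size}
|\theta_c|\asymp|c|/\delta\quad\text{on }\Omega.
\ee
Dilate~$\Delta_y$ to the unit disk and apply
Theorem~\ref{thm: schauder} to the primitive of $\Pi_v\theta_c/|c|$.
By Proposition~\ref{prop: uniform}(c), this gives the upper bound. If
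the lower bound failed, a sequence of these maps would converge
in~$C^1_{\rm loc}$ to a nonconstant, hence injective, map whose
derivative vanishes at the origin. The functions~$\cB$ would
subconverge as well, so the limit would contradict the last assertion
of Theorem~\ref{thm: schauder}.

Since $\theta_c$ is regular, \eqref{eq: size} shows that its primitive
is a complete $C^1$ immersion of the universal cover of~$\Omega$. Its
Gauss map is the covering map. As this map is~$C^1$, the surface is
locally a $C^2$ graph. It satisfies~\eqref{eq: dual} and
hence~\eqref{eq: W}.
\end{proof}

The next proposition is our substitute for the Phragm\'en--Lindel\"of
principle. It says that, near a pole, $\theta_c$ can be approximated
by many-valued solutions that are asymptotic to~$\theta_{c'}$ instead.

\begin{proposition}\label{prop: approx}
Let $a$ be a pole, let $c\ne c'$, and let $E$ be the function that
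Proposition~\ref{prop: uniform} attaches to
$(\theta_c-\theta_{c'})/|c-c'|$ at~$a$. For each $n\ge2$ there is a
continuous path of solutions $\theta^{n,t}$, $0\le t\le1$, on the
$n$-fold cover of $U=\{0<|E|<1\}$, with the following properties.
\begin{enumerate}
\item[(a)] $\theta^{n,0}=\theta_{c'}$.
\item[(b)] Along a sequence $n\to\infty$, we have
$\theta^{n,1}\to\theta_c$ locally uniformly on the universal cover
of~$U$.
\item[(c)] If $0<|E(y)|\le\frac12$, then on each sheet over~$\Delta_y$
the primitive of $\Pi_a(\theta^{n,t}-\theta_{c'})$ has oscillation at
most $C|c-c'|\,\delta(y)^{\alpha/n}$.
\end{enumerate}
The constants $C$ and $\alpha>0$ do not depend on $c$, $c'$, $n$
or~$t$.
\end{proposition}

\begin{proof}
We use the complex structure in which $\xi=\log E$ is a holomorphic
coordinate. Thus $\Pi_a(\theta_c-\theta_{c'})=\gamma\,\d\xi$, where now
$|\gamma|\asymp|c-c'|$.

Given a function~$V$ of~$\xi$, let $\theta$ be the $1$-form determined
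by $N\cdot\theta=0$ and $\Pi_a(\theta-\theta_{c'})=\d V$. The condition
that $\theta$ satisfy~\eqref{eq: dual} confines~$\d V$ to an elliptic
set at almost every point. It is therefore an equation
\be\label{eq: V}
V_{\bar\xi}=\cB(\xi,V_\xi)\qquad(\re\xi<0),
\ee
where $\cB$ is measurable and $2\pi\iC$-periodic in~$\xi$ and has a
uniform Lipschitz constant $k<1$ in its second variable. If
\eqref{eq: V} holds, then $\theta$ is closed, and so is a solution.
Indeed, $\Pi_a\d\theta=0$, while $N\cdot\d\theta=0$ because $\tau$ is
real. Since $\theta_{c'}$ and~$\theta_c$ are solutions,
$\cB(\xi,0)=\cB(\xi,\gamma)=0$. We set $\cB=0$ for $\re\xi\ge0$. Then
$0$ and~$\gamma\xi$ solve~\eqref{eq: V} on the whole plane.

Put $w=\E^{\xi/n}$. In this variable, \eqref{eq: V} becomes an equation
$V_{\bar w}=\cB_n(w,V_w)$ with the same~$k$, and $\cB_n=0$ for
$|w|\ge1$. For each $b\in\bbC$ it has a solution on the whole
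$w$-plane with
\[
V^b(w)=nb\,w+O(1/w)\qquad(w\to\infty),
\]
which depends continuously on~$b$. To obtain it, add to $nb\,w$ the
Cauchy transform of the fixed point of
$g\mapsto\cB_n(w,\,nb+{\mathcal S}g)$. Here $\mathcal S$ is the
Beurling transform, and the map is a contraction of~$L^p$ of the unit
disk when $p>2$ is close to~$2$.

By periodicity, $V^b(\E^{2\pi\iC/n}w)$ solves the same equation. Hence
both $V^b$ and
\[
P^b(w)=V^b(\E^{2\pi\iC/n}w)-V^b(w)
\]
are quasiregular. For $b\ne0$ each has a simple pole at infinity, and
so is a homeomorphism. Moreover, $P^b(0)=0$, and
$P^b=b_nw+O(1/w)$ with $b_n=nb(\E^{2\pi\iC/n}-1)$, so that
$|b_n|\asymp|b|$. The maps $P^b/b_n$ are conformal outside the unit
disk and normalized at infinity, so they lie in a compact family. Thus
\be\label{eq: P}
|P^b(1)|\ge|b|/C,\qquad
|P^b(w)-P^b(w')|\le C|b|\,|w-w'|^{\frac{1-k}{1+k}}
\quad(|w|,|w'|\le2).
\ee

All of this remains true, with continuous dependence on~$\lambda$, if
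$\cB$ is replaced by $\lambda\cB$, $0\le\lambda\le1$. For $\lambda=0$
we have $P^b(1)=b_n$. By homotopy invariance of the degree, we can
therefore choose~$b$, for $\lambda=1$, so that
\[
P^b(1)=2\pi\iC\gamma,\qquad |b|\le C|c-c'|.
\]
Let $\theta^{n,t}$ be the solution defined by~$V^{tb}$. Then (a) is
clear. By quasisymmetry, the oscillation of~$V^{tb}$ on the disk of
radius one about a point~$\xi$ is at most $C|P^{tb}(\E^{\xi/n})|$. So
(c) follows from~\eqref{eq: P}, the H\"older continuity of~$E$, and
the last assertion of Proposition~\ref{prop: uniform}.

To prove~(b), consider the maps $V^b(\E^{\xi/n})-V^b(1)$. They are
quasiconformal on the strips $|\mathrm{Im}\,\xi|<n\pi$, fix~$0$, and
take $2\pi\iC$ to~$2\pi\iC\gamma$. A subsequence converges to a
quasiconformal map~$V$ of the plane, and \eqref{eq: P} shows that
$V(\xi+2\pi\iC)-V(\xi)\equiv2\pi\iC\gamma$. By quasisymmetry, $V$ has
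at most linear growth. Now $V-\gamma\xi$ is periodic, and it is
quasiregular, being a limit of differences of solutions
of~\eqref{eq: V}. It is thus a quasiregular function of~$\E^\xi$ with
at most logarithmic growth at~$0$ and~$\infty$. Its holomorphic factor
has the same growth, so it is constant. Hence $V=\gamma\xi$, which
gives~(b).
\end{proof}

By Theorem~\ref{thm: schauder} and~\eqref{eq: size}, property~(c)
implies
\be\label{eq: sizen}
\delta\,|\theta^{n,t}|\le C\bigl(|c'|+|c-c'|\,\delta^{\alpha/n}\bigr)
\qquad\text{where }0<|E|\le\tfrac12 .
\ee

\section{Surfaces that omit five points}\label{sec: five}

We begin with some consequences of Theorem~\ref{thm: schauder} for
surfaces.

\begin{proposition}\label{prop: limits}
Let $\xb_j$ be surfaces that satisfy relations~\eqref{eq: W} with a
common~$L$ and whose Gauss maps omit a set $Z\subset S^2$. Suppose
that the closed intrinsic ball of radius~$R_j$ about a point~$p_j$ of
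the $j$-th surface is compact.
\begin{enumerate}
\item[(a)] Suppose that $R_j\to\infty$, that $|A|\le1$ on these balls,
and that $|A(p_j)|$ is bounded away from zero. Then, after
translations, a subsequence of the pointed surfaces converges in~$C^2$
to a complete non-planar surface with $|A|\le1$. It satisfies a limit
of the relations, and its Gauss map omits~$Z$.
\item[(b)] If instead $R_j|A(p_j)|\to\infty$, the same conclusion holds
after dilations and a change of base points.
\item[(c)] If a complete surface with $|A|\le1$
satisfies~\eqref{eq: W} and its Gauss map omits~$a$, then
$|A|\le C(L,\epsilon)\dist(N,a)^{1-\epsilon}$ for $0<\epsilon<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Where $|A|\le1$, a surface is a graph over a disk of fixed radius in
each tangent plane. Theorem~\ref{thm: schauder} bounds these graphs
in~$C^{2,\beta}$, and the functions~$h_j$ are equicontinuous. The usual
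diagonal argument gives the limit in~(a). It is not a plane, so it
omits~$Z$ by Hurwitz's Theorem.

For~(b), take as the new base point a maximum point of
$\bigl(R_j-\dist(p_j,\cdot)\bigr)|A|$ on the ball, and dilate so that
$|A|=\frac12$ there. Dilation does not change~$L$, and we obtain
$|A|\le1$ on balls whose radii tend to infinity. Now (a) applies.

For~(c), we need only consider a point~$p$ at which $N$ is close
to~$a$. Then $G=\overline{\Pi_aN}$ is a quasiregular function of
$u=\Pi_a(\xb-\xb(p))$ on a disk of fixed radius, and $0<|G|<1$. Put
$D=-\log|G(0)|$. Harnack's inequality, applied to the holomorphic
factor of~$G$, gives $\bigl|\log|G(u)|+D\bigr|\le CD|u|^\kappa$ for
small~$|u|$, where $\kappa=\kappa(L)>0$. Hence $|G|\le C|G(0)|$ on a
disk of radius comparable to~$D^{-1/\kappa}$. By
Theorem~\ref{thm: schauder}, $|A(p)|\le C|G(0)|D^{1/\kappa}$.
\end{proof}

Let $\xb$ be a surface and $\theta$ a solution for the same relation,
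with $\theta$ defined near~$N(p)$. The tangent form $\d\xb-N^*\theta$
is regular, with a constant that depends only on~$L$. At an umbilic it
equals~$\d\xb$, and elsewhere it is the pullback by the quasiregular
map~$N$ of a difference of solutions. We say that $\xb$ has
\emph{contact} with~$\theta$ at~$p$, or \emph{over}~$N(p)$, if $p$ is a
branch point of this form. The contact is \emph{total} if the form
vanishes near~$p$. For a many-valued~$\theta$, contact means contact
with one of its branches.

\begin{proposition}\label{prop: contact}
Contact has the following properties.
\begin{enumerate}
\item[(a)] At a point of contact, $\d\xb=N^*\theta$, and so
$|A|\,|\theta|\asymp1$.
\item[(b)] Let $\xb_j\to\xb$ in~$C^2$ near~$p$, and let
$\theta^j\to\theta$ uniformly near~$N(p)$. If $\xb_j$ has contact
with~$\theta^j$ at points tending to~$p$, then $\xb$ has contact
with~$\theta$ at~$p$. The converse holds, for large~$j$, if the contact
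at~$p$ is not total.
\item[(c)] If $\xb$ is complete and has total contact with a
solution~$\theta$ whose domain is connected, then it has total contact
with~$\theta$ over every point of that domain.
\item[(d)] If $p$ is not an umbilic and $N(p)\in\Omega$, then $\xb$ has
contact at~$p$ with some~$\theta_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
The form $\d\xb-N^*\theta$ is continuous and has rank two wherever it
is not zero. Thus (a) follows from Proposition~\ref{prop: hol} and the
inverse function theorem. Property~(b) follows from
Proposition~\ref{prop: hol} and Hurwitz's Theorem.

For~(c), take a smooth path in the domain of~$\theta$ that starts at
the point of contact. As long as $\d\xb=N^*\theta$, the Gauss map is a
local diffeomorphism, and the path lifts with length at most
$\int|\theta|$. By completeness, a lift over a half-open interval
extends to the endpoint. By Proposition~\ref{prop: hol}, the identity
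$\d\xb=N^*\theta$ holds near that endpoint too. So the whole path
lifts.

For~(d), put $y=N(p)$ and regard $\xb$ as a function on a neighborhood
of~$y$. Let $X=\Pi_y(\xb-\xb(y))$, and let $Y_c$ be the primitive
of~$\Pi_y\theta_c$ that vanishes at~$y$. By
Proposition~\ref{prop: uniform}(a) and Hurwitz's Theorem, for each
$y'\ne y$ close enough to~$y$ the map $c\mapsto Y_c(y')$ is
bi-Lipschitz. It is therefore onto, and there is a $c=c(y')$ for which
$X-Y_c$ vanishes at both $y$ and~$y'$.

Let $y'\to y$. If $c(y')$ were unbounded, a subsequence of
$(Y_c-X)/|c|$ would converge to the primitive of~$\Pi_y\theta$ for some
$\theta\in\cC_1$. That primitive is injective near~$y$, contrary to
Hurwitz's Theorem. So a subsequence of $c(y')$ has a limit~$c$. By
Hurwitz's Theorem again, $X-Y_c$ is not injective near~$y$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm: main}
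Let $\xb:M\to\bbE^3$ be a complete surface that satisfies a Weingarten
relation~\eqref{eq: W}. If its Gauss map omits five points, then
$\xb(M)$ is a plane.
\end{theorem}

\begin{proof}
Suppose not, and call the five points $a_0,\dots,a_4$. By
Proposition~\ref{prop: limits}(b), there is a relation~\eqref{eq: W}
for which the following class~$\cF$ is not empty: it consists of all
complete non-planar surfaces that satisfy the relation, have
$|A|\le1$, and omit $a_0,\dots,a_4$. Fix this relation, and construct
the solutions~$\theta_c$ with poles $a_1,\dots,a_4$.

Let us say that a solution is \emph{met} over~$y$ if some member
of~$\cF$ has contact with it over~$y$. This is a closed condition:
\begin{enumerate}
\item[$(*)$] If $\theta^j\to\theta$ uniformly near~$y$, and $\theta^j$
is met over $y_j\to y$, then $\theta$ is met over~$y$.
\end{enumerate}
Indeed, $|A|$ is bounded away from zero at the points of contact, by
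Proposition~\ref{prop: contact}(a). So the surfaces subconverge to a
member of~$\cF$, and Proposition~\ref{prop: contact}(b) applies.

By Proposition~\ref{prop: contact}(d), some $\theta_c$ is met. Let $m$
be the infimum of~$|c|$ over all such~$c$. Choose $c_j\to c_*$, with
$|c_*|=m$, so that $\theta_{c_j}$ is met over~$y_j$ and the~$y_j$
converge to a point~$a\in S^2$.

Since $a_0\in\Omega$ is omitted, Proposition~\ref{prop: contact}(c)
shows that no member of~$\cF$ has total contact with any~$\theta_c$.
Hence the set of~$c$ for which $\theta_c$ is met is open. It does not
contain~$0$. Therefore \emph{$\theta_c$ is not met when $|c|\le m$}. In
particular, $\theta_{c_*}$ is not met, and $(*)$ shows that $a$ is a
pole.

Put $c_j'=(1-1/j)\,c_*$, so that $c_j'\ne c_j$. Apply
Proposition~\ref{prop: approx} at~$a$ to the pair $(c_j,c'_j)$,
obtaining a function~$E_j$ and solutions~$\theta_j^{n,t}$.

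We claim first that, \emph{when $j$ is large, no $\theta_j^{n,t}$ is
met over the curve $|E_j|=\frac12$}. These curves lie in a fixed
compact subset of~$\Omega$, and $|c_j-c_j'|\to0$. By
Proposition~\ref{prop: approx}(c), every branch
of~$\theta_j^{n,t}$ is close to~$\theta_{c_*}$ on disks of a fixed
radius about the points of the curve, uniformly in $n$ and~$t$. If the
claim failed, $(*)$ would show that $\theta_{c_*}$ is met.

Fix such a~$j$, so large that also $|E_j(y_j)|<\frac12$. By
Propositions \ref{prop: approx}(b) and~\ref{prop: contact}(b), we can
fix~$n$ so that $\theta_j^{n,1}$ is met over a point where
$|E_j|<\frac12$. From now on we write $c'$, $E$ and~$\theta^t$ for
$c_j'$, $E_j$ and~$\theta_j^{n,t}$.

We claim next that \emph{there is a neighborhood of~$a$ over which no
$\theta^t$ is met}. Suppose instead that $\xb_i\in\cF$ has contact
with~$\theta^{t_i}$ at~$p_i$, and that $N(p_i)\to a$. Write
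$\delta_i=\delta(N(p_i))$.

If $m=0$, then $c'=0$. In this case \eqref{eq: sizen} and
Proposition~\ref{prop: contact}(a) give
$|A(p_i)|\ge\delta_i^{1-\alpha/n}/C$, which contradicts
Proposition~\ref{prop: limits}(c).

If $m>0$, then $|c'|<m$. By \eqref{eq: size} and parts (a) and~(d) of
Proposition~\ref{prop: contact},
\be\label{eq: decay}
|A|\le C\,\delta(N)/m
\ee
everywhere on every member of~$\cF$. On the other hand,
$|A(p_i)|\ge\delta_i/C$ by~\eqref{eq: sizen}. Let $\xb_i$ have contact
at~$p_i$ with~$\theta_{b_i}$. Then $|b_i|\ge m$, and $b_i$ is bounded,
by~\eqref{eq: size}.

Use $u=\Pi_a(\xb_i-\xb_i(p_i))$ as a coordinate on a small disk of
fixed radius. By~\eqref{eq: decay}, the radius can be chosen so that
$N$ maps this disk into~$\Delta_{N(p_i)}$. By
Theorem~\ref{thm: schauder}, the derivatives of $\delta_i^{-1}\Pi_aN$
are equicontinuous near $u=0$. At $u=0$ they have bounded distortion
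and are bounded away from zero. So, after shrinking the disk, we may
assume that $N$ is injective on it and that its image contains a disk
about~$N(p_i)$ of radius comparable to~$\delta_i$.

Let $f_i$, $f_i'$ and~$g_i$ be the primitives, vanishing at $u=0$, of
\[
\Pi_a(\d\xb_i-N^*\theta_{c'}),\qquad
\Pi_a(\d\xb_i-N^*\theta^{t_i}),\qquad
\Pi_a(\d\xb_i-N^*\theta_{b_i}).
\]
They are uniformly quasiregular, and they are uniformly Lipschitz by
\eqref{eq: size}, \eqref{eq: sizen} and~\eqref{eq: decay}. We may thus
assume that they converge. By Proposition~\ref{prop: approx}(c), $f_i$
and~$f_i'$ have the same limit. The~$f_i$ have no branch points,
because $\theta_{c'}$ is not met, while no $f_i'$ is injective
near~$0$. By Hurwitz's Theorem, their common limit is constant.

It follows that $g_i$ and $g_i-f_i$ have the same limit~$g$. Since
$|b_i-c'|\ge m-|c'|>0$, Proposition~\ref{prop: uniform}(c) and
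quasisymmetry show that $g_i-f_i$ is injective, with oscillation
bounded away from zero. Thus $g$ is injective. But no $g_i$ is
injective near~$0$, contrary to Hurwitz's Theorem. This proves the
second claim.

Finally, let $T$ be the set of $t\in[0,1]$ for which $\theta^t$ is met
over some point of $\{0<|E|\le\frac12\}$. By the second claim
and~$(*)$, $T$ is closed. By the first claim, all the contacts in
question lie over $\{|E|<\frac12\}$. None of them is total, since
Proposition~\ref{prop: contact}(c) would then produce a contact over
$\{|E|=\frac12\}$. Hence $T$ is open in~$[0,1]$, by
Proposition~\ref{prop: contact}(b). But $1\in T$ by the choice of~$n$,
and $0\notin T$ because $\theta_{c'}$ is not met. This contradiction
completes the proof.
\end{proof}

\begin{corollary}[Fujimoto]
The Gauss map of a complete non-planar minimal surface in~$\bbE^3$
omits at most four points.
\end{corollary}

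\begin{proof}
This is the case $h\equiv0$.
\end{proof}

\begin{corollary}
Suppose that the principal curvatures $\kappa_1\ge\kappa_2$ of a
complete non-planar surface satisfy $\kappa_2=-\lambda\kappa_1$ for a
constant $\lambda>0$. Then its Gauss map omits at most four points.
\end{corollary}

\begin{proof}
Take $h(r)=r\,(1-\lambda)/(1+\lambda)$.
\end{proof}

\begin{corollary}\label{cor: bounded}
Let $f\in C^1[0,\infty)$ satisfy $f(0)=0$ and $4t\,f'(t)^2<1$ for all
$t\ge0$. If a complete non-planar surface with bounded second
fundamental form satisfies $H=f(H^2{-}K)$, then its Gauss map omits at
most four points.
\end{corollary}

\begin{proof}
Let $r_0$ be an upper bound for~$|z|$, and take
$h(r)=f\bigl(\min(r,r_0)^2\bigr)$.
\end{proof}

Two remarks about the hypotheses are in order.

First, neither condition on~$h$ in~\eqref{eq: W} can be dropped. A
circular cylinder satisfies a relation with $L=0$ and $h(0)\ne0$. It
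also satisfies the relation $h(r)=r$, for which $h(0)=0$ and $L=1$. We
have not decided whether the curvature bound in
Corollary~\ref{cor: bounded} is needed.

Second, the proof uses more than the quasiconformality of the Gauss
map. That property is the inequality $|H|\le L|z|$, which compares a
surface only with the planes. The Lipschitz condition
in~\eqref{eq: W} compares any two solutions with each other, and this
is what allows Proposition~\ref{prop: hol} to be applied to their
difference. Thus we have answered Simon's question for Weingarten
surfaces, and we make no claim about general surfaces with
quasiconformal Gauss map.

\section{Surfaces that are not complete}\label{sec: boundary}

The class of relations~\eqref{eq: W} with a given~$L$ is compact and
invariant under dilation. For this reason Theorem~\ref{thm: main} has
a local form, with a constant that does not depend on the particular
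relation.

\begin{theorem}\label{thm: estimate}
Given $L<1$ and five distinct points of~$S^2$, there is a constant~$C$
with the following property. Let $\xb:M\to\bbE^3$ satisfy a
relation~\eqref{eq: W}, and suppose that its Gauss map omits the five
points. If the closed intrinsic ball of radius~$R$ about $p\in M$ is
compact, then $|A(p)|\le C/R$.
\end{theorem}

\begin{proof}
Otherwise Proposition~\ref{prop: limits}(b) would produce a complete
non-planar surface that contradicts Theorem~\ref{thm: main}.
\end{proof}

\begin{remark}
For minimal surfaces this is Fujimoto's curvature estimate~\cite{Fu}.
For the relations~\eqref{eq: W} it was known when the Gauss image lies
in an open hemisphere~\cite{FGM,BGLZ}. By Theorem~\ref{thm: four},
there is no relation~\eqref{eq: W} and no choice of four points for
which such an estimate holds.
\end{remark}

\end{document}
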